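\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\numberwithin{equation}{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\AAA}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\fP}{\mathfrak{P}}
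\newcommand{\del}{\partial}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Tame reduction of overconvergent isocrystals\\ on finite \'etale covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every overconvergent isocrystal on a smooth variety in characteristic $p$ becomes tame on a finite \'etale cover, and that its wild local monodromy is that of a lisse $\ell$-adic sheaf. No Frobenius structure is assumed, and the exponents may be Liouville numbers. We first show that the Frobenius antecedents of an isocrystal have a limit which extends logarithmically after an alteration. We then replace this limit by an $F$-isocrystal over a finite field, using a fixed point theorem in rigid geometry.
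\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Alterations and finite covers}

Let $X$ be a smooth variety over a field of characteristic $p>0$. In \cite[Theorem~6.3.1]{K3}, Kedlaya proved that an overconvergent $F$-isocrystal on $X$ admits local semistable reduction at every monomial valuation. He treated the other valuations in \cite{K4}, and so proved that the local monodromy becomes unipotent on an alteration of $X$. He later removed the Frobenius structure \cite[Theorem~3.1.3]{Kfam}; the conclusion is then that the isocrystal becomes tame, that is, satisfies the Robba condition along the boundary. Liu \cite{Liu} has extended semistable reduction to varieties over Laurent series fields.

These theorems do not control the ramification of the alteration inside $X$. A lisse $\ell$-adic sheaf, by contrast, becomes tame on a finite \'etale cover, obtained by trivializing a lattice modulo $\ell$. The corresponding question for $F$-isocrystals is raised in \cite[Remark~A.1.2]{K3} and \cite[Remark~7.9]{Knotes}. The literature gives a positive answer for curves (see the latter reference), for unit-root $F$-isocrystals \cite{Tsu}, and for $F$-isocrystals over a finite field, where one can pass to an $\ell$-adic companion \cite[Remark~3.5.4]{Kcomp}. Without Frobenius structure, Langer and Zhang \cite{LZ} treat isocrystals which become constant on a proper cover.

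\subsection{The main theorem}

We answer the question for all overconvergent isocrystals. An \emph{end} of $X$ is a smooth curve mapping to $X$, together with a point of the smooth compactification of that curve. At each end, an overconvergent isocrystal gives a representation of the wild inertia group with finite image (Definition~\ref{D:wild}).

\begin{theorem} \label{T:main}
Let $X$ be a smooth variety over an algebraically closed field of characteristic $p$, and let $E$ be an overconvergent isocrystal on $X$.
\begin{enumerate}
\item[(a)] For each prime $\ell \neq p$, there is a lisse $\overline{\QQ}_\ell$-sheaf on $X$ which has the same rank as $E$ and the same wild monodromy at every end.
\item[(b)] There is a finite \'etale Galois cover $X' \to X$ such that at every end, the wild inertia group acts on $X'$ and on $E$ with the same kernel. In particular, the pullback of $E$ is tame at every end of $X'$.
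\item[(c)] If $E$ has a Frobenius structure, we can also arrange that the pullback is unipotent at every end of $X'$. It then extends to a log-isocrystal with nilpotent residues on every smooth pair whose open part maps to $X'$.
\end{enumerate}
\end{theorem}

Thus the cover has no more wild ramification than $E$ forces on it. In (a) and (b), the exponents of $E$ are arbitrary. When they have Liouville differences, $E$ need not have a logarithmic extension on any alteration, and the main new difficulty is to get around this.

\begin{remark}
Over a perfect field, one obtains a finite \'etale cover making $E$ tame (or unipotent) by descending $X'$ to a finite extension. The theorems of \cite{K4, Kfam} are inputs to our proof. We do not claim that $X'$ has a smooth compactification, which is a question of resolution of singularities. Nor do we treat isocrystals which are overconvergent only along a partial compactification, because our argument uses properness.
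\end{remark}

\subsection{Iterating Frobenius}

The proof iterates Frobenius pullback in both directions. Going backward, we show that the antecedents of $E$ form a bounded sequence. The reason is the convexity which drives \cite{K3}: each antecedent divides a measure of complexity by $q$, up to a bounded error. Any limit of the sequence has the wild monodromy of $E$. Its exponents are limits of digit shifts of those of $E$, so a recurrent limit has no Liouville exponents and extends logarithmically after an alteration.

Going forward, we make the residues nilpotent, specialize to a finite field, and find a periodic point of Frobenius among the log-isocrystals with the given local monodromy. This point is an $F$-isocrystal. Its $\ell$-adic companion is tame on the alteration, and therefore lifts back to $X$.

Several ideas here have earlier sources. Deligne \cite{Dcount} proposed viewing Frobenius as a self-map of a $p$-adic moduli space of connections; see \cite{OS, Lef} for moduli spaces and a Lefschetz formula in that setting. We need periodic points in an arbitrary stable closed subspace, and we get them from traces on individual cohomology groups, not from an alternating sum. Specializing in order to find a periodic object is the strategy of Esnault and Mehta \cite{EM}. Semistable lattices, and the divisibility of Chern classes by Frobenius, are used by Esnault and Shiho \cite{ES}. Our treatment of exponents is Dwork's \cite{Dw}, with uniform constants, and the Tannakian argument in Corollary~\ref{C:periodic} is that of Abe and Esnault \cite{AE}.

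\subsection{Structure of the paper}

In Section~\ref{sec:fixed}, we prove the fixed point theorem.

In Section~\ref{sec:limit}, we construct the limit of the Frobenius antecedents.

In Section~\ref{sec:log}, we study Chern classes and lattices of log-isocrystals.

In Section~\ref{sec:moduli}, we build moduli spaces and find periodic log-isocrystals.

In Section~\ref{sec:main}, we pass to $\ell$-adic sheaves and prove Theorem~\ref{T:main}.

\begin{notation}
Unless otherwise specified, $k$ is algebraically closed of characteristic $p$, and $K$ is a complete discretely valued field of characteristic $0$ with integers $\oo_K$, uniformizer $\varpi$ and residue field $k$. As in \cite{K3}, $K$ carries a lift $\sigma$ of the $q$-power Frobenius. We freely replace $\sigma$ by a power, and $K$ by its compositum with a finite Galois extension of $\QQ_p$. Over an algebraically closed extension $k'$ of $k$, we use the coefficient field $K \otimes_{W(k)} W(k')$. We compare characters of finite groups through fixed embeddings of $\QQ(\mu_\infty)$ into $\overline{K}$ and $\overline{\QQ}_\ell$. Varieties are separated and connected. A \emph{smooth pair} is a smooth variety with a strict normal crossings divisor.
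\end{notation}

\section{Periodic points in rigid geometry} \label{sec:fixed}

This section does not involve isocrystals. In it, $K$ is any complete discretely valued field of characteristic $0$.

\subsection{Traces on coherent cohomology}

\begin{hypothesis} \label{H:inner}
Let $N$ be a nonempty compact separated strictly $K$-analytic space. Let $V: N \to N$ be a morphism which is \emph{inner}, meaning that $V(N)$ lies in the interior of $N$ relative to $K$.
\end{hypothesis}

\begin{lemma} \label{L:trace}
Let $\cF$ be a coherent sheaf, let $u: V^*\cF \to \cF$ be a morphism, and let $T = uV^*$ act on $H^i(N,\cF)$. The nonzero eigenvalues of $T$ in $\overline{K}$ have finite multiplicities and tend to $0$. Their sum $\tr(T)$ is additive in $u$. If $\tr(T^n) = 0$ for all $n \geq 1$, then $1-T$ is bijective.
\end{lemma}
\begin{proof}
Cover $V(N)$ by finitely many affinoids $U_a$, each relatively compact in an affinoid $U'_a \subseteq N$. Restriction from the \v{C}ech complex of $\{U'_a\}$ to that of $\{U_a\}$ is completely continuous. Closed subspaces of $K$-Banach spaces are complemented, so the \v{C}ech complexes of any two finite affinoid covers of $N$ are continuously homotopy equivalent. Hence $T$ is induced by a completely continuous endomorphism, additive in $u$, of a fixed \v{C}ech complex $C^\bullet$. This endomorphism is completely continuous on the first two terms of the exact sequence
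\[
0 \to C^{i-1}/Z^{i-1} \to Z^i \to H^i(N,\cF) \to 0,
\]
where $Z^\bullet$ denotes the cocycles. By the Riesz theory of \cite{Se}, the quotient of their Fredholm determinants is the entire function $\prod (1-\lambda t)$, where $\lambda$ runs over the nonzero eigenvalues of $T$. So $\tr(T)$ is a difference of two ordinary traces. If all $\tr(T^n)$ vanish, this function equals $1$, and the Riesz decomposition at the eigenvalue $1$ shows that $1-T$ is bijective.
\end{proof}

\subsection{Existence of periodic points}

\begin{defn}
A line bundle $L$ on $N$ is \emph{positive} if for each coherent $\cF$, we have $H^i(N, \cF \otimes L^m) = 0$ for $i>0$ and $m \gg 0$. It is enough that some positive power of $L$ have this property.
\end{defn}

\begin{theorem} \label{T:fixed}
Under Hypothesis~\ref{H:inner}, let $L$ be a line bundle having finitely many sections which define an injective map from $N(\overline{K})$ to a projective space. Suppose that for some $q \geq 2$, the bundle $V^{n*}L \otimes L^{-j}$ is positive whenever $n \geq 1$ and $0 \leq j < q^n$. Then $V$ has a periodic point in $N(\overline{K})$.
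\end{theorem}
\begin{proof}
Let $s_0,\dots,s_e$ be sections of $L$ without common zeros, and choose $n$ with $q^n > e+2$. By positivity and the Koszul complex of $s_0^m,\dots,s_e^m$, for $m$ large every section of $V^{n*}L^m$ is a combination of the products $s_a^m s_b^m$ with global coefficients. Replace $V, L, s_a$ by $V^n, L^m, s_a^m$. Write $(s)$ for the ideal generated by the $s_a$ among global sections of line bundles. We now have
\begin{equation} \label{eq:A}
V^* s_a = \sum_b A_{ab} s_b, \qquad A_{ab} \in (s) \cap \Gamma(V^*L \otimes L^{-1}).
\end{equation}

Suppose that there is no periodic point. Fix $i$ and $n \geq 1$, and put $L_n = V^{n*}L$. For $u \in \Gamma(L_n^m \otimes L^{-m})$, let $\tau_m(u)$ be the trace of $uV^{n*}$ on $H^i(N,L^{-m})$. The two composites of a pair of linear maps have the same nonzero eigenvalues with the same multiplicities. Apply this to $wV^{n*}$ and multiplication by $x$ to get
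\begin{equation} \label{eq:cyclic}
\tau_m(xw) = \tau_{m+1}(w\, V^{n*}x) \qquad (x \in \Gamma(L),\ w \in \Gamma(L_n^m \otimes L^{-m-1})).
\end{equation}
It follows that $\tau_{m+1}$ kills all multiples of $x V^{n*}y - y V^{n*}x$, for $x,y \in \Gamma(L)$. Since $V^n$ has no fixed point, finitely many of these sections have no common zero. Since $L_n \otimes L^{-1}$ is positive, their multiples span $\Gamma(L_n^m \otimes L^{-m})$ for $m$ large. Thus $\tau_m = 0$ for $m$ large.

By \eqref{eq:A} and \eqref{eq:cyclic}, every value of $\tau_m$ on $(s)$ is a value of $\tau_{m+1}$ on $(s)$. Consequently $\tau_m$ vanishes on $(s)$ for \emph{every} $m$, $n$ and $i$.

Now consider the exact Koszul complex with terms $\cG_j = \wedge^j \cO^{e+1} \otimes L^{-j}$. The matrix $A$ defines a map $V^*\cG_\bullet \to \cG_\bullet$ which is the identity in degree $0$. Let $T$ denote the resulting operators on cohomology. For $j \geq 1$, each power $T^n$ on $H^i(N,\cG_j)$ is $V^{n*}$ followed by a matrix with entries in $(s)$, so it has trace zero. By Lemma~\ref{L:trace}, $1-T$ is bijective on these groups. Splitting the complex into short exact sequences and applying the five lemma, we find that $1-T$ is bijective on $H^0(N,\cO)$. But it kills the function $1$, a contradiction.
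\end{proof}

\section{Limits of Frobenius antecedents} \label{sec:limit}

In this section, we replace an arbitrary overconvergent isocrystal by one which has the same wild monodromy and no Liouville exponents.

\subsection{Wild monodromy}

We allow ends to be defined over any algebraically closed extension of $k$. A component of the boundary of a smooth pair then has a \emph{generic end}, given by the geometric generic fibre of a local projection transverse to it. At each end, an overconvergent isocrystal gives a solvable $\nabla$-module over the Robba ring. We call the isocrystal \emph{tame} there if this module satisfies the Robba condition. For exponents and their weak equivalence, see \cite[Chapter~13]{Kbook}. We use the following known results.

\begin{theorem} \label{T:inputs}
Let $E$ be an overconvergent isocrystal on a smooth variety $X$.
\begin{enumerate}
\item[(a)] At any end, $E$ becomes tame over a finite Galois extension of the local field \cite[Theorem~22.1.4]{Kbook}.
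\item[(b)] There are a projective smooth pair $(Y,D)$ and an alteration $Y \setminus D \to X$ such that $E$ is tame at the generic ends of $D$ \cite[Theorem~3.1.3]{Kfam}. If $E$ has a Frobenius structure, one can make it unipotent there \cite[Theorem~2.4.4]{K4}.
\item[(c)] Suppose $X = Y \setminus D$ for a smooth pair. For each component $D_i$, let $\Sigma_i \subset \ZZ_p$ be a set in which no difference is a nonzero integer or a Liouville number. If $E$ is tame at the generic end of each $D_i$, with an exponent having entries in $\Sigma_i + \ZZ$, then $E$ extends uniquely and functorially to a convergent log-isocrystal with exponents in the $\Sigma_i$. (Combine the Christol--Mebkhout theorem \cite[Theorem~13.6.1]{Kbook} with \cite[\S 2 and Theorem~3.16]{Sh}.)
\item[(d)] Frobenius pullback $F^*$ is an autoequivalence of the category of overconvergent isocrystals on $X$ \cite{Laz}.
\end{enumerate}
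\end{theorem}

\begin{defn} \label{D:wild}
Take an extension as in (a), with wild inertia group $P$, and let $z$ be a coordinate on the corresponding annulus. For $h \in P$, we have $|h(z)/z - 1| < 1$ near the boundary. So $P$ acts semilinearly on the pullback of $E$ in two ways: by descent, and by Taylor series. The ratio of these actions is a linear horizontal action of $P$, whose traces are constants. We call the resulting character of $P$ the \emph{wild monodromy} of $E$ (compare \cite[\S 1.6]{Kfam}).

This character is additive in exact sequences, and is compatible with pullback along finite maps of curves. For a quasi-unipotent module, it is the usual one. The group $P$ acts trivially exactly when the horizontal sections on maximal discs descend, that is, exactly when $E$ is tame.
\end{defn}

\begin{notation}
For the rest of the section, fix $E$ of rank $r$ on $X$, with $\dim X = d$. Define $E_0 = E$ and $F^*E_{m+1} \cong E_m$. We assume that $q \geq 4$ and that $\sigma$ fixes the number field $K \cap \QQ(\mu_{p^\infty})$. Then all $E_m$ have the same wild monodromy. \emph{Bounded} will mean bounded independently of $m$.
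\end{notation}

\subsection{Bounded models}

We use the Dwork--Robba estimate \cite[\S IV.3]{DGS} in the following form. Let $M$ be a normed differential module of rank $n$ over the completion of a rational function field for a Gauss norm, with derivation $\del = \del/\del x$. If its intrinsic radius is at least $\lambda$ and $|x\del|_M \leq c$, then
\[
|x^j\del^j/j!|_M \leq C(n,c)\, j^{n-1} \lambda^{-j} \qquad (j \geq 1). \tag{DR}
\]

\begin{defn}
Let $\cU$ be a nonprincipal ultrafilter on the positive integers. Let $K_\infty$ be the ring of bounded sequences in $K$, modulo those which tend to $0$ along $\cU$. This is the coefficient field attached to the ultrapower $k_\infty$ of $k$. A bounded sequence of functions on a closed polydisc or annulus has a coefficientwise \emph{limit} over $K_\infty$, which converges on the interior. There the tails of the series are uniformly small, so limits commute with ring operations, derivatives and Gauss norms.
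\end{defn}

\begin{defn}
A \emph{chart} is a nonempty affine open $X^\circ \subseteq X$ with a finite \'etale map $\pi: X^\circ \to \AAA^d$. Charts form a basis of the topology \cite{Ketale}. Let $A_s$ be the algebra of the polydisc $|x_i| \leq p^s$. For $s>0$ small, $\pi$ lifts to a finite \'etale $A_s$-algebra $B_s$. The $\sigma$-linear map $x_i \mapsto x_i^q$ extends to $\varphi: B_s \to B_{s/q}$.

A \emph{bounded model} on the chart consists of some $s>0$ and a realization of each $E_m$ over $B_s$ as the image of an idempotent matrix of fixed size. We require the following to be bounded: the idempotents, the connection matrices, and the matrices over $B_{s/q}$ of the isomorphisms $\varphi^*E_{m+1} \cong E_m$ and their inverses. The limit of a bounded model is a $\nabla$-module of rank $r$. By (DR) with $\lambda = 1$, it is an overconvergent isocrystal on $X^\circ_{k_\infty}$.
\end{defn}

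Put $M_m = \pi_*E_m$ and $n = \rank M_m$. Write $T(M_m,u)$ for the generic radius of convergence at the Gauss point of $A_u$, normalized as in \cite[\S 4.2]{K3}. It is log-concave in $u$, and equals $1$ at $u=0$.

\begin{remark} \label{R:uniform}
In a bounded model, log-concavity gives $T(M_m,u) \geq p^{-\beta u}$ with $\beta$ independent of $m$. Consider two overconvergent lifts of a map into the chart. By (DR), the Taylor isomorphisms between the two pullbacks of $E_m$ are bounded on a neighborhood independent of $m$. So a bounded model restricts to one on any smaller chart. It also restricts to an annulus at any end, with the Frobenius lift $t \mapsto t^q$.
\end{remark}

\begin{prop} \label{P:bounded}
Each chart admits a bounded model. We may choose it so that the $M_m$ have bases in which the connections, and the isomorphisms $\varphi^*M_{m+1} \cong M_m$ and their inverses, have bounded matrices.
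\end{prop}
\begin{proof}
Choose $s$ so small that $M_0$ is defined over $A_s$ and $\lambda = T(M_0 \oplus B_s,s)$ exceeds $|p|^{1/(p-1)}$. Suppose that $M_m$ is defined over $A_s$, with $T(M_m,u) \geq \lambda^{u/s}$ for $u \in [0,s]$. Then $\mu_q^d$ acts on $M_m \otimes A_{s/q}$ by Taylor series. By the Frobenius antecedent theorem (\cite[\S 10.4]{Kbook}, \cite[\S\S 4.3--4.4]{K3}), the invariants realize $M_{m+1}$ over $A_s$, together with its $B_s$-module structure. Moreover,
\begin{equation} \label{eq:decomp}
M_m \otimes A_{s/q} = \bigoplus_{a \in \{0,\dots,q-1\}^d} x^a M_{m+1}, \qquad T(M_{m+1},u) = T(M_m,u/q)^q.
\end{equation}
So our supposition holds for all $m$.

Let $R$ be the ring of operators generated by the power-bounded elements $B_s^\circ$ and the $p^c\del_i$, where $c \geq 0$ is chosen so that the latter preserve $B_s^\circ$. Let $\cN_0$ be the $R$-module spanned by finitely many generators of $M_0$. Let $\cN_{m+1}$ be the $R$-module spanned by the components, under \eqref{eq:decomp}, of the elements of $\cN_m$. By (DR), each $\cN_m$ is a bounded subset of $M_m$. On the fibre of $M_m$ at the Gauss point of $A_u$, let $|\cdot|_{m,u}$ be the largest norm whose unit ball contains $\cN_m$. The $\del_i$ are bounded for these norms.

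We claim that $\varphi^*|\cdot|_{m+1,u}$ and $|\cdot|_{m,u/q}$ agree up to a bounded factor. One inequality follows from $\cN_m \subseteq \sum_a x^a\cN_{m+1}$. For the other, apply (DR) to $M_m$ to see that the projectors in \eqref{eq:decomp} are bounded for $|\cdot|_{m,u/q}$. The derivations of $M_{m+1}$ are the $(qx_i^{q-1})^{-1}\del_i$, so they are bounded for the restriction of this norm. Now (DR) for $M_{m+1}$ shows that all elements of $R$ are uniformly bounded for it. This proves the claim.

Choose a generator $\omega_m$ of $\wedge^n M_m$, and put
\[
\nu_m(u) = \log \sup \{ |v_1 \wedge \cdots \wedge v_n/\omega_m|_u : v_i \in \cN_m \}.
\]
This function is convex and nondecreasing. Scale $\omega_m$ so that $\nu_m(0) = 0$. A unit on a polydisc has constant absolute value, so the claim gives
\[
\nu_{m+1}(s) \leq \nu_m(s/q) + C \leq \nu_m(s)/q + C.
\]
Hence $\nu_m(s)$ is bounded.

Fix a rational $s' \in (0,s)$; we may assume $p^{s'} \in |K^\times|$. We claim that for some $c'$, each $p^{-c'}\cN_m$ contains a basis $f_m$ of $M_m \otimes A_{s'}$ with $|{\wedge} f_m/\omega_m|_0 \geq p^{-c'}$. Finite projective modules on a polydisc are free \cite{Lu}, so for each $m$ some $c'$ works. If the least such $c'$ is unbounded, choose an ultrafilter along which it tends to infinity.

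Choose an $n$-tuple $e_m$ in $\cN_m$ such that $\delta_m = {\wedge} e_m/\omega_m$ has $|\delta_m|_0 = 1$. By Cramer's rule, the coordinates of elements of $\cN_m$ with respect to $e_m$ are bounded functions divided by $\delta_m$. Their limits span a finite module of rank $n$ over $A_{s'} \widehat{\otimes} K_\infty$. This module is stable under the limiting connection, so it is projective, hence free. After a small perturbation, a basis is the limit of tuples $f_m$ in $p^{-c'}\cN_m$ with $c'$ fixed.

The limit of ${\wedge} f_m/\omega_m$ generates the ideal spanned by all limits of functions $v_1 \wedge \cdots \wedge v_n/\omega_m$ with $v_i \in \cN_m$. This ideal is nonzero. It is stable under the $\del_i$, because $\del_i\omega_m/\omega_m$ is bounded. So it is the unit ideal. Thus for a set of $m$ in the ultrafilter, ${\wedge} f_m/\omega_m$ is a unit of $A_{s'}$ with norm bounded below. This contradiction proves the claim.

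Since $\nu_m$ is bounded, the supremum norm of the basis $f_m$ agrees with $|\cdot|_{m,u}$ up to a bounded factor for $u \leq s'$. So the required matrices, and those of multiplication by generators of $B_s$, are bounded at the Gauss points, and hence on the polydiscs. Finally, the separability idempotent of $B_{s'}$ cuts $E_m$ out of $B_{s'} \otimes M_m$.
\end{proof}

\begin{lemma} \label{L:independent}
The limits along $\cU$ of two bounded models on a chart have isomorphic semisimplifications.
\end{lemma}
\begin{proof}
Let $g_m$ be the identity of $E_m$, viewed as a map from one model to the other. If $g_0$ is defined over $B_s$, then so is every $g_m$, by descent along $\varphi$. Fix $j \leq r$, and let $\nu_m(u)$ be the logarithm of the norm of $\wedge^j g_m$ over $A_u$. It is convex, and $\nu_{m+1}(u) = \nu_m(u/q) + O(1)$. As above, $\nu_m(s) - \nu_m(0)$ is bounded. So after rescaling by constants, $\wedge^j g_m$ has a nonzero horizontal limit $v_j$.

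The tuple $(v_1,\dots,v_r)$ satisfies all multihomogeneous equations which hold for the exterior powers of an isomorphism. Over the fraction field, it is therefore a complete collineation \cite{Th}. That is, it comes from a sequence of nonzero maps, starting with $v_1$, in which each goes from the kernel to the cokernel of the preceding one, and the last is bijective. If the first few maps have total rank $j$, then $v_j$ gives an isomorphism of determinant lines, and $v_{j+1}$ is its tensor product with the next map. By induction all these maps are horizontal. They identify the graded pieces of filtrations of the two limits.
\end{proof}

\subsection{Exponents in the limit}

Let $\tau: \ZZ_p \to \ZZ_p$ be the digit shift, defined by $a - q\tau(a) \in \{0,\dots,q-1\}$. We apply it to tuples entry by entry.

\begin{lemma} \label{L:exponent}
Take the model of Proposition~\ref{P:bounded}, and an end of the chart at which $\pi^*M_0$ is tame. Then the pullbacks of the $M_m$, and their limit, satisfy the Robba condition on a common annulus. There is a tuple $b \in \ZZ_p^n$, independent of $\cU$, such that the limit has an exponent weakly equivalent to $\lim_{\cU} \tau^m(b)$.
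\end{lemma}
\begin{proof}
We keep the names $M_m$ for the pullbacks. By Remark~\ref{R:uniform}, their intrinsic radii are uniformly close to $1$ near the boundary. So on a common annulus, $M_{m+1}$ is the Frobenius antecedent of $M_m$, and all satisfy the Robba condition. By (DR), so does the limit.

Let $\Pi_{\nu,a}$ be the projector onto the part of $M_m$ where $\mu_{q^\nu}$, acting by Taylor series, has character $\zeta \mapsto \zeta^a$. By (DR), its norm is at most $p^{C\nu}$ on a given closed subannulus. For $a \in \ZZ_p^n$, let $S_{\nu,a}$ be the matrix whose columns are the $\Pi_{\nu,a_i}f_{m,i}$. Each $\Pi_{\nu,a}$ is a sum of projectors of level $\nu+1$. By multilinearity, we can choose the digits of a tuple $b_m$ successively so that the constant coefficient of $\det S_{\nu,b_m}$ has absolute value at least $1$ for all $\nu$. Then $b_m$ is an exponent of $M_m$. These conditions pass to the limit, so $\lim_\cU b_m$ is an exponent of the limit module.

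Fix $\nu \geq 1$ and a closed subannulus of positive length. Let $S = S_{\nu,b_m}$. Let $S'$ be the Frobenius pullback of the corresponding matrix for $M_{m+1}$, written in the basis $f_m$. The meromorphic matrix $Q = S^{-1}S'$ satisfies
\[
Q_{ij}(\zeta t) = \zeta^{qb_{m+1,j} - b_{m,i}}\, Q_{ij}(t) \qquad (\zeta \in \mu_{q^\nu}).
\]
As functions of the logarithm of the radius, $\log|\det S|$ and $\log|Q_{ij}\det S|$ are convex and at most $O(\nu)$. At the midpoint of the interval, the first is at least $0$. Expanding $\det Q$ shows that the second is at least $-O(\nu)$ there, for all $(i,j)$ in the graph of some permutation. For these $(i,j)$, both functions have slopes $O(\nu)$ at the midpoint, hence so does $\log|Q_{ij}|$. But its slopes are congruent to $qb_{m+1,j} - b_{m,i}$ modulo $q^\nu$. Thus, up to permutation, $qb_{m+1}$ and $b_m$ differ modulo $q^\nu$ by integers of absolute value at most $C\nu$. Here $C$ is independent of $m$ and $\nu$.

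Put $b = b_0$ and $C' = C+2$. We claim that $b_m$ and $\tau^m(b)$ are related in the same way, with constant $C'$. Indeed, the claim for $(m,\nu+1)$ bounds the error for $(m+1,\nu)$ by $((C+C')(\nu+1)+q)/q$, and this is at most $C'\nu$ because $q \geq 4$. Now take the limit in $m$.
\end{proof}

\begin{lemma} \label{L:recurrent}
For any $b \in \ZZ_p^n$, we can choose $\cU$ so that the group generated by $1$ and the entries of $\lim_\cU \tau^m(b)$ contains no Liouville number.
\end{lemma}
\begin{proof}
Let $\Omega$ be a minimal nonempty closed $\tau$-stable set of limit points of the sequence $\tau^m(b)$. Choose $\cU$ so that the limit $b'$ lies in $\Omega$. Let $l$ be a linear form with integer coefficients. Then $l(x) - q\,l(\tau x)$ is always an integer of absolute value at most some $c$. So
\[
\Omega' = \{x \in \Omega: l(x) \in \ZZ \cap [-c-1,c+1]\}
\]
is closed and $\tau$-stable. Suppose that $l(b')$ is a Liouville number. For infinitely many $\nu$, it is then congruent modulo $q^{2\nu}$ to an integer of size $O(\nu)$. For large such $\nu$, $l(\tau^\nu b')$ is congruent modulo $q^\nu$ to an integer in $[-c-1,c+1]$. By compactness $\Omega'$ is nonempty, so $\Omega' = \Omega$. This gives $l(b') \in \ZZ$, a contradiction.
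\end{proof}

\begin{theorem} \label{T:limit}
For suitable $\cU$, there is an overconvergent isocrystal $E_\infty$ of rank $r$ on $X_{k_\infty}$ with the following properties.
\begin{enumerate}
\item[(a)] It has the same wild monodromy as $E$ at every end of $X$.
\item[(b)] There are a projective smooth pair $(Y_0,D_0)$ over $k$, whose open part is dominant and generically finite over $X$, and a finitely generated group $\ZZ \subseteq \Sigma_0 \subset \ZZ_p$ without Liouville numbers, such that $E_\infty$ extends to a convergent log-isocrystal on $(Y_0,D_0)_{k_\infty}$ with exponents in $\Sigma_0$.
\end{enumerate}
\end{theorem}
In (a), an end over $k'$ is viewed as an end of $X_{k_\infty}$ over the ultrapower $k'_\infty$.
\begin{proof}
Cover $X$ by finitely many charts, and apply Proposition~\ref{P:bounded} to each. On the first chart, apply Theorem~\ref{T:inputs}(b) to $\pi^*M_0$ to get $(Y_0,D_0)$. Concatenate the tuples given by Lemma~\ref{L:exponent} at the generic ends of $D_0$, and choose $\cU$ by Lemma~\ref{L:recurrent}.

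Restriction of overconvergent isocrystals to a dense open subset of a smooth variety is fully faithful and preserves irreducibility \cite[Theorem~5.2.1, Proposition~5.3.1]{K1}. So by Lemma~\ref{L:independent}, applied on a chart contained in all the others, the semisimplified limits glue to an isocrystal $E_\infty$. On the first chart, the limit of the $E_m$ is a summand of that of the $\pi^*M_m$. Hence Theorem~\ref{T:inputs}(c) gives (b).

Any end of $X$ is an end of one of the charts. Pass to a Galois extension of its local field over which $\pi^*M_0$ is tame. By Lemma~\ref{L:exponent} and (DR), the Taylor series in Definition~\ref{D:wild} converge uniformly in $m$ on a fixed closed annulus. So the wild monodromy of the limit is the limit of the wild monodromy characters of the $E_m$. These all equal that of $E$, which proves (a).
\end{proof}

\section{Log-isocrystals and their lattices} \label{sec:log}

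In this section, we prepare to place log-isocrystals in a moduli space. We must allow objects which are not convergent, because convergence is not a Zariski closed condition.

\subsection{Local structure}

\begin{hypothesis} \label{H:log}
Let $\Lambda$ be either $W(k)$ or a $p$-adically complete flat lift of a smooth $\FF_p$-algebra. Let $(Y,D)$ be a projective smooth pair over $\Lambda/p$, with geometrically connected fibres of dimension $d$ and very ample class $H$. Put $U = Y \setminus D$. Let $G$ be a finite group acting on $(Y,D)$, faithfully on each fibre, such that the stabilizer of a point preserves each component of $D$ through that point.
\end{hypothesis}

\begin{defn}
Affine open subsets of $(Y,D)$ have formal lifts $(\tilde Y, \tilde D)$ over $\Lambda$. Let $B$ be a $\Lambda$-algebra in which $p$ is nilpotent. A \emph{crystal over $B$} is a collection of finitely presented, $B$-flat modules over the sheaves $\cO_{\tilde Y} \otimes B$, with integrable quasi-nilpotent log-connections, glued by Taylor isomorphisms \cite[Theorem~6.2]{Kato}. If $pB = 0$, this is a flat family of log-connections on $Y$ with nilpotent $p$-curvature.

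A crystal $\cE$ over $\oo_K$ is a compatible system of crystals over the $\oo_K/\varpi^n$. We call it a \emph{lattice} in $E = \cE[1/p]$, and call $\cE/\varpi\cE$ its \emph{reduction}. Let $\Sigma \subset \ZZ_p$ be a subgroup with $\Sigma \cap \ZZ = 0$. We call $E$ a \emph{$\Sigma$-isocrystal} if it is locally free on each $\tilde Y_K$ and its residues have eigenvalues in $\Sigma$. Thus a $0$-isocrystal has nilpotent residues.
\end{defn}

A convergent log-isocrystal, or a $\Sigma$-isocrystal, has a lattice with torsion-free reduction: intersect it with a $\nabla$-stable lattice at the generic point of $Y$.

We consider isocrystals in two settings. In the first, $\Lambda = W(k)$ and $F^*$ is $\sigma$-linear. In the second, $\Lambda = W(\FF_q)$, the field $K$ is finite over $\QQ_p$, and $F^*$ is the $K$-linear pullback along the $q$-power Frobenius of $Y$.

\begin{lemma} \label{L:local}
\begin{enumerate}
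\item[(a)] A saturated subobject of a $\Sigma$-isocrystal, and the quotient by it, are $\Sigma$-isocrystals. The $\Sigma$-isocrystals form a Tannakian category.
\item[(b)] Let $\cE$ be a lattice with torsion-free reduction of rank $r$. In each component of each open stratum of $(Y,D)$, choose a point, and lift it to the corresponding stratum of $\tilde Y$. Suppose that in each resulting fibre of $E$, the joint generalized eigenspaces of the residues with eigenvalues in $\Sigma$ have total dimension at least $r$. Then $E$ is a $\Sigma$-isocrystal.
\end{enumerate}
\end{lemma}
\begin{proof}
Complete $E$ at a point of $\tilde Y_K$, and take horizontal sections in the nonlogarithmic variables. We get a torsion-free module $\widehat E$ over $R = K[[t_1,\dots,t_e]]$, with commuting operators $\theta_i = t_i\del_i$. Let $W \subset \widehat E$ be the sum of their joint generalized eigenspaces with eigenvalues in $\Sigma$. Since $\Sigma \cap \ZZ = 0$, it is finite dimensional and surjects onto the corresponding part of the fibre.

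A nonzero subconnection of $\Frac(R) \otimes W$ contains a joint eigenvector with eigenvalues in $\Sigma$. Expanding in iterated Laurent series shows that this vector lies in $W$. By induction, every subconnection is spanned by a subspace of $W$. In particular $R \otimes W \to \widehat E$ is injective. For a $\Sigma$-isocrystal it is bijective by Nakayama's lemma, and (a) follows.

In (b), the locus where $E$ is not locally free is stable under logarithmic vector fields. So it is a union of components of closed strata of codimension at least $2$. The residue along a component of $D$ has constant characteristic polynomial, so the hypothesis puts its eigenvalues in $\Sigma$. At each chosen point, $R \otimes W \to \widehat E$ is generically bijective. It is bijective at the height one primes other than the $(t_i)$ because it is horizontal, and at $(t_i)$ because both sides have exponents in $\Sigma$. As the source is free and the target is torsion-free, it is bijective. So the bad locus is empty.
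\end{proof}

\begin{defn} \label{D:character}
Let $E$ be a $G$-equivariant $\Sigma$-isocrystal, and let $h \in G$ fix a geometric point $y$. Let $E_y$ be the value of $E$ on the Teichm\"uller lift of the log-point $y$. This is functorial for morphisms of pairs. Write $\chi_E(h,y)$ for the trace of $h$ on $E_y$.

Concretely, $E_y$ is the fibre at a lift $\tilde y$ of $y$ in the same stratum. The element $h$ acts through a lift which fixes $\tilde y$ and multiplies the equations of $\tilde D$ there by roots of unity of order prime to $p$. This description makes sense in families. Hence $\chi_E(h,y)$ is constant as $y$ moves in a smooth connected subvariety of the fixed locus $Y^h$ contained in an open stratum. Partition each $Y^h$, including $Y^1 = Y$, into finitely many such subvarieties, and choose a point $y$ in each. We call the resulting $(h,y)$ the \emph{test pairs}.
\end{defn}

\begin{remark} \label{R:agree}
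Suppose that $Y$ is a curve, $E$ is convergent, and $h$ has $p$-power order. Then the horizontal automorphism of Definition~\ref{D:wild} extends over the residue disc of $y$, by means of the logarithmic Taylor series. Evaluating at the center shows that its trace is $\chi_E(h,y)$.
\end{remark}

\begin{remark} \label{R:closed}
By Lemma~\ref{L:local}(b), an equivariant lattice with torsion-free reduction of rank $r$ gives a $0$-isocrystal with prescribed $\chi$ if and only if, for each test pair,
\[
\dim E_y \Big/ \sum_i \mathrm{Res}_i^r E_y \geq r, \qquad \dim E_y/(h-\zeta)E_y \geq m_\zeta \quad (\zeta \in \mu_{\#G}).
\]
Here the $m_\zeta$ are the prescribed multiplicities of the eigenvalues of $h$, which sum to $r$. These conditions say that certain Fitting ideals vanish.
\end{remark}

\subsection{Chern classes}

\begin{defn}
The class in $K_0$ of the reduction of a lattice depends only on $E$, and is additive in exact sequences. It defines the Chern character $\ch(E)$ and the Hilbert polynomial $P_E$. We say that $E$ is \emph{balanced} if $\ch_i(E) \td_j(Y) H^{d-i-j} = 0$ for all $i>0$ and $j \geq 0$. Since $F^*$ multiplies these numbers by $q^i$, it is equivalent to say that $P_{F^{n*}E} = \rank(E) P_\cO$ for all $n \geq 0$.
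\end{defn}

\begin{prop} \label{P:balanced}
Suppose that $\Lambda = W(k)$ and that $\Sigma$ contains no Liouville number. Then every convergent $\Sigma$-isocrystal $E$ is balanced.
\end{prop}
\begin{proof}
Let $I$ be the set of pairs consisting of a component of $D$ and an exponent of $E$ along it. Let $a \in \Sigma^I$ be the tuple of these exponents. For $w \in \ZZ^I$, let $E(w)$ be the extension of $E|_U$ with exponents $a+w$. Fix $j>0$ and a cycle of dimension $j$, and let $c(w) \in \QQ$ be the degree of $\ch_j(E(w))$ on this cycle.

Raising one coordinate of $w$ by $1$ replaces $E(w)$ by the kernel of its projection onto a generalized eigenspace of the residue on some $E(w)|_{D_i}$. Raising that coordinate again tensors this eigenspace with $\cO(-D_i)$. Raising another coordinate attached to $D_i$ leaves the eigenspace unchanged. Raising a coordinate attached to another component modifies it along the intersection in the same manner. So each $(j+1)$-fold difference of the classes $[E(w)]$ is supported in codimension $j+1$. Thus $c$ is a polynomial of degree at most $j$ with rational coefficients.

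Suppose $a + w \equiv 0 \pmod{q^n}$. The $n$-th antecedent of $E|_U$ is tame with exponents $(a+w)/q^n$, so by Theorem~\ref{T:inputs}(c), $E(w)$ is a pullback under $F^n$. Hence $c(w)$ is divisible by $q^{nj}$, up to a fixed denominator. So $c$ vanishes to order $j$ at the $p$-adic point $-a$. This means that $c(w) = c_j(w+a)$, where $c_j$ is the homogeneous part of $c$ of degree $j$.

Let $l$ be a partial derivative of $c_j$ of order $j-1$. It is a rational linear form, and $l(a)$ is the value at $0$ of the same derivative of $c$. So $l(a) \in \QQ \cap \QQ\Sigma = 0$. Euler's identity now gives $c(0) = c_j(a) = 0$.
\end{proof}

\emph{Semistable} will mean torsion-free and Gieseker semistable with respect to subconnections. The next lemma adapts Langton's argument \cite[\S 2.B]{HL}.

\begin{lemma} \label{L:langton}
An irreducible $\Sigma$-isocrystal $E$ has a lattice with semistable reduction.
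\end{lemma}
\begin{proof}
Put $\delta(\cF') = P_{\cF'} - \rank(\cF')P_E/\rank(E)$. Suppose that for every lattice with torsion-free reduction, the maximum of $\delta$ on subconnections of the reduction is positive. Choose the lattice to minimize first the degree $e$ of this maximum, and then its leading coefficient. Let $\bar\delta$ be $\delta$ modulo terms of degree less than $e$. Let $\cB$ be a saturated subconnection of the reduction $\cF$ which maximizes $\bar\delta$, and has the greatest rank among such. Subject to our earlier choices, choose the lattice $\cE_0$ to minimize $\rank \cB$.

Put $\cG = \cF/\cB$, so that $\bar\delta<0$ on nonzero subconnections of $\cG$. The reduction $\cF_1$ of $\cE_1 = \ker(\cE_0 \to \cG)$ sits in an exact sequence $0 \to \cG \to \cF_1 \to \cB \to 0$. By minimality, the corresponding $\cB_1$ meets $\cG$ trivially, and has the same rank and the same $\bar\delta$ as $\cB$. So $\cG \to \cG_1$ is injective, and bijective in codimension $1$. Repeating, we get an increasing sequence of subsheaves $\cG_n$ of the double dual of $\cG$. It stabilizes, and we may assume that it is constant.

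Then multiplication by $\varpi$ identifies the successive quotients $\cE_n/\cE_{n+1}$. By completeness on each $\tilde Y$, the quotient $\cE_0/\bigcap_n \cE_n$ is a lattice with reduction $\cG$. This contradicts irreducibility.
\end{proof}

\begin{lemma} \label{L:subbalanced}
The irreducible constituents of a balanced $\Sigma$-isocrystal $E$ are balanced.
\end{lemma}
\begin{proof}
Every $\Sigma$-isocrystal has degree $0$: by the residue formula on a lifted curve, the degree lies in $\Sigma \cap \ZZ$. The sheaf underlying a semistable connection of degree $0$ has $\mu_{\max}$ bounded in terms of its rank \cite{La14}. So by Lemma~\ref{L:langton}, for each constituent $S$ and each $n$, $P_{F^{n*}S}$ is the Hilbert polynomial of a torsion-free sheaf $\cF$ of degree $0$, with $\mu_{\max}$ bounded independently of $n$. Write it as $\sum_j a_j m^{d-j}$.

We show by induction on $j \geq 2$ that $a_j$ is bounded. The sum of the $a_j$ over the constituents is constant, so an upper bound suffices. By \cite[Theorem~4.4]{La04}, the reflexive hulls of those $\cF$ with $a_2$ above a given constant form a bounded family. This bounds $a_2$ from above. It then shows that all $\cF$ embed in one sheaf $\cO(c)^N$.

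For $j>2$, restrict $\cF$ to a general linear section $Y_j$ of dimension $j$. Its further restriction to a general hyperplane is a subsheaf of $\cO(c)^N$ with Hilbert polynomial in a finite set. By Mumford's theorem, this restriction is $m_0$-regular for a fixed $m_0$. Hence $H^i(Y_j,\cF(m_0)) = 0$ for $i \geq 2$, and $\chi(Y_j,\cF(m_0)) \leq h^0(Y_j,\cO(c+m_0)^N)$. This bounds $a_j$ from above.

Finally, $a_j$ is a polynomial in $q^n$. Being bounded, it is constant, so $S$ is balanced.
\end{proof}

\subsection{Stable pairs}

We rigidify lattices in the manner of \cite{HLf}. Fix a section $y_0$ of $U$.

\begin{defn}
A \emph{pair} over $B$ is a crystal $\cE$ with Hilbert polynomial $rP_\cO$, together with linear maps $\alpha_g: \cE_{gy_0} \to B^r$ for $g \in G$. It is \emph{stable} if each geometric fibre is semistable, and has no nonzero subconnection which has Hilbert polynomial proportional to $P_\cO$ and is killed by all $\alpha_g$.
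\end{defn}

An endomorphism $u$ of a geometric fibre with $\alpha u = 0$ is zero, since its image is such a subconnection. By d\'evissage, stable pairs have no nontrivial automorphisms. The group $G$ acts on the set of stable pairs. Write $\gr E$ for the graded object of the socle filtration of $E$. If $E$ is equivariant, then so is $\gr E$, with the same $\chi$.

\begin{lemma} \label{L:pair}
If $E$ is a balanced equivariant $\Sigma$-isocrystal of rank $r$, then $\gr E$ arises from a $G$-invariant stable pair over $\oo_K$.
\end{lemma}
\begin{proof}
Assume $E = \gr E$. Choose an isomorphism $\alpha_1: E_{y_0} \to K^r$, and let the $\alpha_g$ be its translates. By Lemmas~\ref{L:langton} and~\ref{L:subbalanced}, $E$ has a lattice $\cE$ with semistable reduction $\cF$. Scale it so that $\alpha$ is integral.

Let $\cB \subseteq \cF$ be the largest subconnection of the forbidden kind, and put $\cG = \cF/\cB$. If $\cB \neq 0$, replace $\cE$ by $\varpi^{-1}\ker(\cE \to \cG)$. The reduction remains semistable, $\alpha$ remains integral, and the old $\cG$ injects into the new one. If this process never stops, the $\cG$ stabilize, as they have bounded rank and proportional Hilbert polynomials. The last step in the proof of Lemma~\ref{L:langton} then gives a nonzero subobject of $E$ killed by $\alpha$, which is absurd. So a stable lattice exists.

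Suppose that $\cE' \not\subseteq \cE$ are two stable lattices, and take the least $c>0$ with $\varpi^c\cE' \subseteq \cE$. The image of $\varpi^c\cE'$ in $\cF$ contradicts stability. So the stable lattice is unique, and hence $G$-invariant.
\end{proof}

\subsection{Restriction to a curve}

In this subsection $\Lambda = W(\FF_q)$. Let $C \subseteq Y$ be a smooth curve transverse to $D$, cut out by sections $s_1,\dots,s_{d-1}$ of a very ample line bundle.

\begin{lemma} \label{L:lefschetz}
Restriction of $0$-isocrystals from $Y$ to $C$ is fully faithful.
\end{lemma}
\begin{proof}
We must extend a horizontal section of $E|_C$, and may enlarge the fields to do so. Take a general section $s_0$, and consider the curves $s_i = t_is_0$. Over an affine neighborhood $T$ of $0 \in \AAA^{d-1}$, they form a smooth proper family transverse to $D$, with a base point $y \in U$. Lift the family, its divisor and the section $y$ over a formal lift $\tilde T$.

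The relative logarithmic de Rham cohomology sheaves of $E$ on $\tilde T_K$ are coherent and carry connections. So they are locally free and commute with base change. The zeroth one embeds horizontally in the constant connection $E_y \otimes \cO$, so it is constant. Thus our section extends over the family, and hence over an open subset of $Y$ containing $C \setminus \{s_0 = 0\}$.

A second choice of $s_0$ extends the section to an open neighborhood of $C$. The complement has codimension at least $2$, since it misses $C$. As $E$ is locally free, the section extends across it.
\end{proof}

\begin{cor} \label{C:periodic}
Let $E$ be a semisimple equivariant $0$-isocrystal. Suppose that for some $n \geq 1$, $E|_C$ and $F^{n*}E|_C$ have isomorphic semisimplifications. Then $F^{a*}E \cong F^{b*}E$ equivariantly for some $a<b$.
\end{cor}
\begin{proof}
The functor $F^{n*}$ permutes the constituents of $E|_C$. Let $S$ be a subobject of $E|_C$ or of $F^{n*}E|_C$. Then $\det S$ is fixed by a power of $F^*$, so it underlies an $F$-isocrystal of rank $1$ on a proper curve over a finite field. By class field theory, some tensor power of $\det S$ is constant \cite{Cr}. A generator of that power is a horizontal tensor, which extends to $Y$ by Lemma~\ref{L:lefschetz}. So the monodromy group on $Y$ fixes this tensor, and therefore preserves the fibre of $S$. That is, $S$ extends to $Y$.

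It follows that the constituents of $E$ and $F^{n*}E$ remain irreducible on $C$. By Lemma~\ref{L:lefschetz}, the two objects have the same constituents. Comparing lengths shows that $F^{n*}E$ is semisimple, so $F^{n*}E \cong E$. Every equivariant structure on $E$ is a subobject of the induced object $\bigoplus_g g^*E$, which is semisimple as an equivariant object. So there are finitely many up to isomorphism, and two of the $F^{jn*}E$ agree.
\end{proof}

\section{Moduli and periodic isocrystals} \label{sec:moduli}

In this section, we apply Theorem~\ref{T:fixed} inside the moduli space of connections on a curve. The moduli space of pairs serves to show that the connections which extend to $Y$ form a closed subspace. We assume that $\Lambda/p$ is smooth over $\FF_p$; we do not assume that $Y$ lifts.

\subsection{The moduli space of pairs}

We use the following results of Langer \cite{La14, La21}. On a projective smooth pair over a noetherian base, the semistable log-connections with a given Hilbert polynomial have a quasi-projective moduli space $M$. It is the quotient, in the sense of geometric invariant theory, of the scheme $R$ which parametrizes connections with a basis of sections of a high twist. Langton's theorem holds for these connections.

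In characteristic $p$, write $\psi$ for the tuple of nonleading coefficients of the characteristic polynomial of the $p$-curvature. It takes values in the sections of the Frobenius pullback of $\bigoplus_{i=1}^r \mathrm{Sym}^i\,\Omega^1(\log D)$. The locus in $M$ where $\psi$ vanishes is proper.

\begin{lemma} \label{L:products}
Let $A$ be a polynomial ring over $\Lambda$, let $B_0$ be a quotient of $A/p$, and let $\cF$ be a crystal over $B_0$. Consider the abelian category of quasicoherent $p$-power torsion crystals with $A$-action, with no flatness or finiteness required. For each coherent object $\cG$, the functors $J \mapsto \Ext^i(\cG,\cF \otimes_{B_0} J)$ commute with products of $B_0$-modules.
\end{lemma}
\begin{proof}
By the five lemma, we may assume $p\cG = 0$. On a lift $\tilde Y$, our category consists of the modules over the noetherian ring $\cD$ of logarithmic PD differential operators which are torsion for a certain ideal. This ideal is generated by $p$ and by lifts of the central $p$-curvature elements of $\cD/p$. So it has the Artin--Rees property \cite[\S 4.2]{MR}. Injective objects on $\tilde Y$ are therefore injective $\cD$-modules, and hence $p$-divisible. Their direct images give enough injectives on $Y$.

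If $I^\bullet$ is such a resolution of $\cF \otimes J$, then $I^\bullet[p]$ is a complex of injective quasicoherent $\cD/p$-modules. Its cohomology is $\cF \otimes J$ in degrees $0$ and $1$, and zero elsewhere. This reduces us to $\Ext$ over $\cD/p$. Resolving $\cG$ by finite sums of modules $\cD/p \otimes \cO(-m)$ reduces us further to the functors $H^i(\cF(m) \otimes J)$. These commute with products, because $R\Gamma(\cF(m))$ is a perfect complex of $B_0$-modules.
\end{proof}

\begin{prop} \label{P:moduli}
Stable pairs are represented by a formal scheme $\fP$, formally of finite type over $\Lambda$, whose reduced subscheme is projective over $\Lambda/p$. The functions $p$ and $\psi$ generate an ideal of definition.
\end{prop}
\begin{proof}
We first work modulo $p$, without the nilpotence condition. The choices of $\alpha$ form an affine $R$-scheme. A one-parameter subgroup has a limit on this scheme when it corresponds to a filtration by subconnections with Hilbert polynomials proportional to $P_\cO$, whose part of positive weight is killed by $\alpha$. By the numerical criterion \cite[\S 2]{King}, the stable pairs form both the stable and the semistable locus for the determinant character, taken with the appropriate sign. Their stabilizer schemes are trivial, so the quotient $P_1$ is a fine moduli scheme. It is projective over $M$, because the scalars act on $\alpha$ with a single nonzero weight. Its reduced closed subscheme $P_0 = \{\psi = 0\}$ is thus projective. Modulo $p$, our functor $\fP$ is the completion of $P_1$ along $P_0$.

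We now restrict $\fP$ to an affine open $\Spec B_0 \subseteq P_0$. For $x \in \fP(B)$, let $I(x) \subset B$ be the ideal of the preimage of $P_0$. It is finitely generated and nilpotent. We show by induction that the subfunctor $I(x)^{n+1} = 0$ is represented by a $\Lambda$-algebra $B_n$ of finite type.

For a $B_0$-module $J$, let $\Ex(J)$ classify square-zero extensions $B' \to B_n$ by $J$, together with a lift to $B'$ of the universal pair $(\cE,\alpha)$. These data have no automorphisms, because $\Spec B_n \to \fP$ is a monomorphism. Flat modules patch along nilpotent surjections, so $\fP$ preserves fibre products of rings along such surjections. Hence $\Ex$ is additive and left exact.

It also commutes with products. This is clear for the extensions $B'$, and for lifts of $\alpha$ once $\cE$ is lifted. To treat $\cE$, write $B_n = A/I$ with $A$ a polynomial ring, and lift $A \to B_n$ to $B'$. Put $\cF = \cE \otimes B_0$. A lift of $\cE$ is an extension of $\cE$ by $\cF \otimes J$ on which $I$ acts through the map $I \otimes \cE \to \cF \otimes J$ determined by $B'$. So Lemma~\ref{L:products} applies.

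By Watts's theorem, $\Ex$ is represented by a module $J_0$. Let $(B_{n+1},x)$ be the universal extension. Modulo $I(x)^{n+1} \subseteq J_0$, the point $x$ is classified by a map from $B_n$, which splits the extension. By universality, $J_0 = I(x)^{n+1}$, and so $I(x)^{n+2} = 0$.

Given $x' \in \fP(B)$ with $I(x')^{n+2} = 0$, pull back the extension $B \to B/I(x')^{n+1}$ along the classifying map from $B_n$. Universality then gives a unique map $B_{n+1} \to B$ inducing $x'$. Finally, $\Spec B_{n+1}/p$ is a subscheme of $P_1$, so $B_{n+1}$ is of finite type. This completes the induction, and the formal spectra of the rings $\varprojlim B_n$ glue.
\end{proof}

Since stable pairs are rigid, the closed formal subscheme $\fP^G$ carries an equivariant universal crystal. Being balanced is an open and closed condition on $\fP$.

\subsection{Frobenius on the moduli space of a curve}

Let $C$ be a smooth projective geometrically connected curve over $\FF_q$, with a reduced divisor and a rational point. Lift these to $\tilde C$ over $W(\FF_q)$. Let $K$ be a finite extension of $W(\FF_q)[1/p]$ with $p \in \varpi^2\oo_K$. Let $R \to M$ be as above, for log-connections of rank $r$ and degree $0$ on $\tilde C_{\oo_K}$. We view it as a quotient by a group $\SL_a$. In characteristic $0$, a connection with nilpotent residues is semistable, and its point in $M$ records its semisimplification.

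\begin{remark} \label{R:psi}
If a connection in characteristic $0$ has a $\nabla$-stable lattice, then $\psi$ modulo $p$ does not depend on the lattice. Indeed, at the generic point of $C$, two lattices have bases which differ by a constant diagonal matrix. So the matrices of $\nabla_\del^p$ in these bases are conjugate. It follows that $\psi$ depends only on the semisimplification.
\end{remark}

\begin{prop} \label{P:curve}
The connections with nilpotent residues which have a lattice with $\psi \equiv 0 \pmod{\varpi}$ form a compact analytic domain $N$ in a reduced closed subspace of $M_K^{\mathrm{an}}$. Frobenius pullback is an inner endomorphism $V$ of $N$. A power of the ample line bundle on $M$ satisfies the hypotheses of Theorem~\ref{T:fixed}.
\end{prop}
\begin{proof}
Take the reduced flat closure in $R$ of the locus of nilpotent residues. Adjoin the functions $\tilde\psi/\varpi$, for local lifts $\tilde\psi$ of $\psi$, to get an affine $R$-scheme $R'$. Its quotient $M'$ by $\SL_a$ is affine and of finite type over $M$ \cite{Ses}. Let $N$ be the generic fibre of the $\varpi$-adic completion of $M'$. The quotient map sends closed invariant sets to closed sets, also after base change. So each point of $N(\overline{K})$ lifts to an integral point of $R'$. With Langton's theorem, this identifies the points of $N$.

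Use a subscript $s$ for special fibres. Since $p \in \varpi^2\oo_K$, the functions $\psi/\varpi$ give a well-defined invariant map from $R'_s$ to an affine space $\AAA$. The map $R'_s \to R_s \times \AAA$ is a closed immersion. By geometric reductivity, a $p$-power of $\psi/\varpi$ descends to $M'_s$, and defines a finite map $M'_s \to M_s \times \AAA$. Its first component lands in the proper locus $\psi = 0$. So $M'_s$ is projective over $\AAA$. By Serre vanishing, a line bundle on the completion of $M'$ which is ample on $M'_s$ is positive on $N$.

A very ample power $L$ of the polarization of $M$ pulls back to $R$ as $\lambda(\cE) = \det R\Gamma(\cE \otimes \xi)$. Here $\cE$ is the universal bundle, and $\xi \in K_0(\tilde C)$ has Euler characteristic $0$ (compare \cite[\S 8.1]{HL}). On $C$, the class $F_*\xi - q\xi$ has rank and degree $0$. It is torsion, because $\FF_q$ is finite. After replacing $L$ by a power, we may assume that it vanishes.

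Over the completion of $R'$, $\cE$ is a crystal, so we can form $F^{n*}\cE$. By the projection formula, the line bundle
\[
\lambda(F^{n*}\cE) \otimes \lambda(\cE)^{-q^n}
\]
is equivariantly trivial modulo $\varpi$. We claim that some $p$-power of it descends to a line bundle on the completion of $M'$ which is trivial modulo $\varpi$.

Let $\Spec A \subseteq R'$ be the preimage of an affine open in $M'$. The groups $H^i(\SL_a,A)$ are finite modules over the invariants \cite{vdK}. For $i>0$ they vanish after inverting $p$, so each is killed by a power of $p$. Completing the Hochschild complex, we see that invariants commute with completion, and that the continuous $H^1$ of $\widehat A$ is killed by a power of $p$. Lift the given trivialization to a generator over $\widehat A$. The group acts on it by a cocycle congruent to $1$ modulo $\varpi$. Taking logarithms shows that a $p$-power of this cocycle is the coboundary of a unit congruent to $1$. The resulting invariant generators prove the claim.

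So for some $b \geq 1$, $\lambda(F^{n*}\cE)^b$ descends to a line bundle $L_n$ with reduction $L^{bq^n}$. On the generic fibre, $F^{n*}\cE$ has nilpotent residues, so by relative GAGA it defines a map to $M_K^{\mathrm{an}}$. Sections of $L^b$ pull back to invariant sections, which descend to sections of $L_n$ on $N$. Hence this map factors through $N$. By Remark~\ref{R:psi}, a Frobenius pullback has $\psi \equiv 0 \pmod p$. So for $n=1$ we obtain $V: N \to N$, and we have $V^{n*}L^b \cong L_n$ for all $n$. This gives the required positivity.

Finally, $V(N)$ specializes into the fibre of $M'_s$ over $0 \in \AAA$. That fibre is proper, so $V$ is inner \cite{Te}.
\end{proof}

\subsection{Periodic isocrystals}

\begin{theorem} \label{T:periodic}
Suppose $\Lambda = W(\FF_q)$, and let $E$ be a balanced equivariant $0$-isocrystal. After finite extensions of $\FF_q$ and $K$, there is an equivariant $0$-isocrystal $E'$ with $\chi_{E'} = \chi_E$ and an equivariant isomorphism $F^*E' \cong E'$.
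\end{theorem}
\begin{proof}
We first choose a curve. By noetherianity, there is a finite set of points of $U$ such that each sheaf parametrized by $\fP$ is locally free at one of them. There are also finitely many tangent vectors, at further distinct points, on which no nonzero element of the target space of $\psi$ vanishes identically. By Bertini's theorem, there is a smooth complete intersection curve $C$, transverse to $D$, which contains these points and tangent vectors. Enlarge the fields so that all of our data are rational, and take $N$ as in Proposition~\ref{P:curve}.

Let $Q$ be the locus in the generic fibre of $\fP^G$ over $K$ consisting of balanced $0$-isocrystals with character $\chi_E$. It is Zariski closed by Remark~\ref{R:closed}; give it the reduced structure. Restriction to $C$ defines $f: Q \to M_K^{\mathrm{an}}$. The space $Q$ is separated, and it has no boundary because the reduced subscheme of $\fP$ is proper.

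By our choice of $C$ and Remark~\ref{R:psi}, $f^{-1}(N)$ is the locus where the universal lattice on $Y$ has $\psi \equiv 0 \pmod{\varpi}$. This locus is compact by Proposition~\ref{P:moduli}. So $f^{-1}(N) \to N$ is proper, and its image $Z$ is Zariski closed by Kiehl's theorem.

If $E_1$ comes from a point of $Q$, then $F^*E_1$ is balanced and has the same character at the test pairs. By Lemma~\ref{L:pair}, $\gr F^*E_1$ comes from a point of $f^{-1}(N)$. So $V(Z) \subseteq Z$. The same argument applied to $E$ shows that $Z$ is nonempty. Theorem~\ref{T:fixed} gives a periodic point of $Z$. Lift it to $Q$, pass to the graded object, and apply Corollary~\ref{C:periodic}.
\end{proof}

\section{Tame reduction on finite \'etale covers} \label{sec:main}

We now produce $\ell$-adic sheaves, first on an alteration and then on $X$.

\subsection{Specialization to a finite field}

Let $(Y,D)$ and $G$ be as in Hypothesis~\ref{H:log} over $k$. Spread them out over a smooth $\FF_p$-subalgebra $\Lambda/p \subset k$, and choose a lift $\Lambda \to W(k)$. We may assume that the components of the strata have geometrically connected fibres, and that $y_0$ and the test points extend to sections, each contained in an open stratum.

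\begin{prop} \label{P:specialize}
Let $E$ be a balanced equivariant $\Sigma$-isocrystal over an algebraically closed extension of $k$. Then some closed fibre $Y_s$ carries a balanced equivariant $0$-isocrystal, with coefficients in a finite extension of $\QQ_p$, which has the same character as $E$ at the test pairs.
\end{prop}
\begin{proof}
Let $K$ denote the coefficient field of $E$. We may assume that it contains a primitive $\#G$-th root of unity $\zeta$, fixed by $\sigma$. We carry $\zeta$ along in order to compare characters. By Lemma~\ref{L:pair}, each $\gr F^{n*}E$ gives an $\oo_K$-point of the balanced part of $\fP^G$. Infinitely many lie in one affine open $\mathrm{Spf}\, B$. Their limit along an ultrafilter is a continuous map $x: B \to \oo_{K_\infty}$.

The residues of $F^{n*}E$ are killed by their characteristic polynomials, which tend to $T^r$ because $F^*$ multiplies exponents by $q$. So the $n$-th point satisfies the conditions of Remark~\ref{R:closed}, with these polynomials in place of $T^r$. The vanishing of minors passes to the limit. Hence $x$ satisfies the conditions of Remark~\ref{R:closed} as stated.

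Let $J$ be an ideal of definition of $B$, and choose $e$ with $x(J^e) \subseteq p\,\oo_{K_\infty}$. Let $B' \subseteq \oo_{K_\infty}$ be the image of a restricted power series ring over $\Lambda$, whose variables map to $\zeta$, to the images of topological generators of $B$, and to the elements $x(j)/p$ for $j$ running over generators of $J^e$. Then $B \to B'$ is continuous for the $p$-adic topology of $B'$, and the Fitting ideals vanish in $B'$.

The ring $B'$ has no $p$-torsion, and $\Spec B'/p \to \Spec \Lambda/p$ is dominant and of finite type. So this map is faithfully flat over a dense open subset, over which each $B'/p^n$ is then flat over $\Lambda/p^n$. Choose a closed point $s$ there, and a lift $\Lambda \to W(\kappa(s))$. The ring $B' \widehat{\otimes}_\Lambda W(\kappa(s))$ is nonzero, flat and topologically of finite type over $W(\kappa(s))$. It therefore has a point in the integers of a finite extension of $\QQ_p$.
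\end{proof}

\subsection{Companions}

\begin{defn}
Let $\cL$ be an equivariant lisse $\overline{\QQ}_\ell$-sheaf on $U$, tame with unipotent monodromy along $D$. Let $h$ fix $y$, and let $U_{(y)}$ be the preimage of $U$ in the strict henselization of $Y$ at $y$. Write $\chi_\cL(h,y)$ for the trace on $\cL$ of any lift of $h$ to the universal tame cover of $U_{(y)}$. This does not depend on the lift, because the tame fundamental group is a normal subgroup acting unipotently. It is invariant under specialization of $y$, hence locally constant on $Y^h$.
\end{defn}

Fix an isomorphism $\overline{\QQ}_p \cong \overline{\QQ}_\ell$. We use two facts about an overconvergent $F$-isocrystal on a smooth variety over a finite field.
\begin{itemize}
\item It has a \emph{companion}, that is, a semisimple lisse Weil sheaf with the same characteristic polynomials of Frobenius. If the isocrystal has unipotent monodromy along a good boundary, then the companion is tame with unipotent monodromy \cite{Abe, AE, Kcomp}.
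\item On a curve, companions have local Weil--Deligne representations with the same semisimplification \cite[Th\'eor\`eme~9.8]{Dconst}, \cite{Abe, CL}.
\end{itemize}

\begin{prop} \label{P:ladic}
With notation as in Proposition~\ref{P:specialize}, there is an equivariant lisse $\overline{\QQ}_\ell$-sheaf $\cL$ on $U_k$, tame with unipotent monodromy, such that $\chi_\cL(h,y) = \chi_E(h,y)$ for all $h$ and all geometric points $y$ of $Y^h$.
\end{prop}
\begin{proof}
Apply Proposition~\ref{P:specialize} and Theorem~\ref{T:periodic} to obtain $E'$ on $Y_s$, with a Frobenius structure $\Phi$. By Dwork's trick $E'$ is convergent, so it gives an equivariant overconvergent $F$-isocrystal on $U_s$. Choose $\overline{\QQ}_p \cong \overline{\QQ}_\ell$ to respect $\zeta$.

Let $U^\circ \subseteq U_s$ be the locus where $G$ acts freely. Descend $E'$ to $U^\circ/G$, take a companion, and pull it back to $U^\circ$. By Chebotarev's theorem, the result is the restriction of the companion $\cL_s$ of $E'$ on $U_s$. So $\cL_s$ is equivariant.

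Let $(h,y)$ be a test pair and let $m \geq 1$. Consider the form of $Y_s$ over $\FF_{q^m}$ with Frobenius endomorphism $hF^m$. Both $E'$ and $\cL_s$ descend to it. They are companions over $U^\circ$, since they come from $U^\circ/G$, and hence over $U_s$, again by Chebotarev's theorem. The point $y$ is rational on this form. Restrict to a curve which is smooth at $y$ and not contained in $D$, and compare the traces of Frobenius at $y$. This gives
\[
\tr(h\Phi^m, E'_y) = \tr(\tilde h \tilde F^m, \cL_s),
\]
where $\tilde h$ and $\tilde F$ are fixed lifts to the universal tame cover of $U_{(y)}$. Both sides are linear combinations of $m$-th powers of nonzero numbers. So equality holds for $m=0$ too, which says that $\chi_{E'}(h,y) = \chi_{\cL_s}(h,y)$.

Tame covers of the geometric fibre at $s$ lift uniquely over the strict henselization of $\Spec \Lambda/p$ at $s$ (\cite[Expos\'e~XIII]{SGA1}, \cite[Appendix]{LO}). So $\cL_s$ lifts with its equivariant structure, and its monodromy remains unipotent. Embed the strict henselization in $k$, and let $\cL$ be the resulting sheaf on $U_k$. Its character is constant along the test sections. Hence $\chi_\cL$ and $\chi_E$ agree at the test pairs, and therefore everywhere.
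\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Take $E_\infty$, $(Y_0,D_0)$ and $\Sigma_0$ as in Theorem~\ref{T:limit}. Choose a $\QQ$-linear map $\rho: \QQ_p \to \QQ$ with $\rho(1) = 1$, and $n \geq 1$ with $n\rho(\Sigma_0) \subseteq \ZZ$. Put $\Sigma = \Sigma_0 \cap \ker\rho$. Then $\Sigma \cap \ZZ = 0$ and $n\Sigma_0 \subseteq \Sigma + \ZZ$.

Let $\overline X$ be a compactification of $X$. Take a finite normal extension of $k(X)$ which contains $k(Y_0)$ and $n$-th roots of local equations for the components of $D_0$. Apply de Jong's equivariant theorem \cite[Theorem~7.3]{dJ} to a model of this field dominating $Y_0$ and $\overline X$. We get $(Y,D)$ and $G$ over $k$ as in Hypothesis~\ref{H:log}, a map $Y \to Y_0$, and a $G$-invariant alteration $Y \to \overline X$. Here $U$ is the preimage of $X$, and $k(Y)^G$ is purely inseparable over $k(X)$.

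Each component of $D_0$ pulls back to $n$ times a divisor. So at the generic ends of $D$, $E_\infty$ is tame with exponents in $n\Sigma_0$. By Theorem~\ref{T:inputs}(c), it extends to an equivariant convergent $\Sigma$-isocrystal on $(Y,D)_{k_\infty}$. This is balanced by Proposition~\ref{P:balanced}. Let $\cL$ be the sheaf on $U$ given by Proposition~\ref{P:ladic}.

We next descend $\cL$ to $X$. If $h$ fixes $y \in U$, then $\chi_\cL(h,y) = r$, because $E_\infty$ comes from $X$. So stabilizers act trivially on the stalks of $\cL$, and $\cL$ descends to $U/G$. The map $U/G \to X$ is a finite universal homeomorphism outside a subset of $X$ of codimension at least $2$. By Zariski--Nagata purity, $\cL$ descends to $X$.

Now consider an end of $X$, with curve $C$, and let $x \in X$ be the image of the generic point of $C$. Since $X$ is smooth, some valuation ring of its function field dominates $\cO_{X,x}$ and has the same residue field. By properness, $U/G$ then has a point over $x$ with purely inseparable residue extension. So after a purely inseparable cover, $C$ lifts to $U/G$.

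Let $\Gamma \to Y$ be the smooth proper model of a component of $C \times_{U/G} U$. The stabilizer of this component in $G$ surjects onto the automorphism group of the normal extension of function fields. So each element of the inertia group at our end acts on $\Gamma$ through some $h \in G$, which fixes the image $y \in Y$ of a point over the end. Its trace on $\cL$ is $\chi_\cL(h,y)$. For an element of wild inertia, the trace on $E_\infty$ is $\chi_{E_\infty}(h,y)$, by functoriality and Remark~\ref{R:agree}. These are equal, so Theorem~\ref{T:limit}(a) yields (a).

For (b), choose a lattice in $\cL$, and let $X'$ be the Galois cover cut out by its reduction modulo $2\ell$. The kernel of reduction is a pro-$\ell$ group, while wild inertia is pro-$p$. So wild inertia has the same kernel on $X'$ as on $\cL$, and hence as on $E$. At an end of $X'$ the cover splits, so $E$ is tame there.

For (c), use $E$ itself in place of $E_\infty$, with $\Sigma = 0$; this is possible by Theorem~\ref{T:inputs}(b). The pullback of $E$ to $\Gamma$ is then unipotent, and $\chi_E(h,y)$ is the trace of $h$ on the semisimplified local monodromy representation of $E$. So the comparison above holds on the whole inertia group. At an end of $X'$, the eigenvalues of inertia on $\cL$ are roots of unity congruent to $1$ modulo $2\ell$, so they equal $1$. Hence $E$ is unipotent there. This applies to the generic ends of any smooth pair whose open part maps to $X'$, and \cite[Theorem~6.4.5]{K1} gives the logarithmic extension.
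\end{proof}

\end{document}
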